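\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{dfn}{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
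We give a method for bounding the probability that a random walk on a linear group visits a given subset. It uses greatest common divisors instead of finite quotients. As an application, the set of proper powers in a finitely generated linear group which is not virtually solvable is shown to be exponentially small over every field and for every generating probability measure, with no symmetry or moment assumption. For the simple walk with respect to a symmetric generating set $\Sigma$ of a subgroup of $\GL_n$, the rate is at least $c(n)/|\Sigma|$, and this order is optimal. Lubotzky and Meiri treated finitely supported symmetric walks in characteristic zero, with a rate depending on the group and on the generators.
\end{abstract}

\title[Powers in linear groups over arbitrary fields]{Boxes and common divisors in group theory:\\ Powers in linear groups over arbitrary fields}
\author{Claude}
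\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The group large sieve shows that a subset of a linear group is rarely visited by a random walk by examining its images in many finite quotients. It needs these quotients to be expanders, and it needs the subset to miss a definite part of each of them. Here we develop a Diophantine method which needs neither. This introduction describes the method and outlines the proof of its application, Theorem A. We begin with the problem and its history.

For a group $\Gamma$ put $\Pow(\Gamma):=\{x^m\mid x\in\Gamma,\ m\ge2\}$. By a theorem of Mal'cev, the $m$-th powers in a finitely generated nilpotent group contain a subgroup of finite index. In the opposite direction, Hrushovski, Kropholler, Lubotzky and Shalev \cite{HKLS} showed that a finitely generated linear group which is covered by finitely many translates of its set of $m$-th powers, for some $m\ge2$, is virtually solvable. Lubotzky and Meiri treated all exponents at once, and in a quantitative form. Given a probability measure $\mu$ on $\Gamma$, let $w_k$ be the product of $k$ independent elements with law $\mu$.

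\begin{thm}[Lubotzky--Meiri \cite{LM}]\label{LM}
Let $\Gamma\le\GL_n(\C)$ be finitely generated and not virtually solvable. Let $\mu$ be uniform on a finite symmetric generating set whose Cayley graph is not bipartite. Then $\Prob(w_k\in\Pow(\Gamma))\le Ce^{-\alpha k}$ for some $C,\alpha>0$ depending on $\Gamma$ and $\mu$.
\end{thm}

The restrictions in this theorem come from its proof. The rate $\alpha$ is inherited from the super-strong approximation theorem \cite{SGV}. The finiteness of the support is used to bound $m$ in terms of $k$. In characteristic $p$ super-strong approximation is known only in part \cite{Br,LS,BB2}, and there is a further obstacle: every semisimple element of a finite group of Lie type in characteristic $p$ is a $p$-th power.

Later work has gone in several directions. Bary-Soroker and Garzoni \cite{BG} applied the sieve to thin sets over number fields, and to separable covers for arithmetic groups over function fields. Becker and Breuillard proved that random walks escape from subvarieties at a uniform rate in every characteristic \cite{BB1}, and deduced uniform expansion modulo almost all primes \cite{BB2}. The first of these results does not apply to the proper powers directly, since they are Zariski dense. For symmetric walks on hyperbolic groups, de la Salle \cite{dlS} showed that the probability of a proper power decays at the rate of the spectral radius. Our main result removes all of the above restrictions from Theorem \ref{LM}.

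\begin{thmA}
For every $n$ there is $c=c(n)>0$ with the following property. Let $\Gamma$ be a finitely generated subgroup of $\GL_n$ over an arbitrary field, which is not virtually solvable. Let $\mu$ be a probability measure on $\Gamma$.
\begin{itemize}
\item[1.] Suppose that $\mu$ gives mass at least $\beta>0$ to every element of a set $\Sigma$ such that $\Sigma^{-1}\Sigma$ generates a subgroup of finite index. Then
$$\Prob\big(aw_kb\in\Pow(\Gamma)\big)\le Ce^{-c\beta k}\qquad(k\ge1,\ a,b\in\Gamma),$$
where $C$ depends only on $\Gamma$. In particular, if $\mu$ is uniform on a finite symmetric generating set $\Sigma$, the bound is $Ce^{-ck/|\Sigma|}$.
\item[2.] If the support of $\mu$ generates $\Gamma$, then there are $C,\alpha>0$ such that the same probability is at most $Ce^{-\alpha k}$ for all $k,a,b$.
\end{itemize}
\end{thmA}

Thus, in any characteristic, a finitely generated linear group which is covered by finitely many translates of $\Pow(\Gamma)$ is virtually solvable. The identity is a proper power, so Kesten's criterion \cite{Ke} gives a converse to Theorem A: for a symmetric generating measure, $\Pow(\Gamma)$ is exponentially small \emph{if and only if} the finitely generated linear group $\Gamma$ is not virtually solvable.

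One might hope for a rate governed by the spectral radius, as in \cite{dlS}, or for a constant $C$ depending only on $n$ and $|\Sigma|$. Both are impossible, and the order $1/|\Sigma|$ cannot be improved.

\begin{prop}\label{sharp}
\begin{itemize}
\item[1.] There is a sequence of finite symmetric generating sets $\Sigma$ of $\SL_4(\Z)$, with $|\Sigma|\to\infty$ and spectral radius tending to $0$, for which $w_k$ is a square with probability at least $(1-24/|\Sigma|)^k$ for every $k$.
\item[2.] For every $k$ there is a group $\SL_3(\Z)\le\Gamma\le\SL_3(\overline\Q)$ with a symmetric generating set $\Sigma$, $|\Sigma|\le21$, such that every product of $k$ elements of $\Sigma$ is a square in $\Gamma$.
\end{itemize}
\end{prop}

Our value of $c(n)$ is very small, and we do not determine the exact rate of decay for a given walk.

Let us sketch the idea in $\SL_2(\Z)$. Let $x$ have an eigenvalue $\lambda$ with $|\lambda|>1$, and let $g=x^m$, $m\ge2$. By the Cayley--Hamilton theorem $g=ux+u'I$ with $u,u'\in\Z$, and $|u|\ge|\lambda|^{m-1}\ge|\frac12\tr g|^{1/2}$. So a proper power is congruent to a scalar matrix modulo a very large integer. Now suppose that $s_1,s_2,s_3$ are small matrices in general position, that $a$ is large, and that each $as_j$ is a proper power with trace of size about $\|a\|$. Then $a$ is proportional to $s_j^{-1}$ modulo an integer $u_j$ of size at least about $\|a\|^{1/2}$, and the $u_j$ are almost coprime. The $4\times4$ determinant formed by the entries of $a,s_1^{-1},s_2^{-1},s_3^{-1}$ is divisible by every $u_j$ and has size at most about $\|a\|$. Hence it vanishes, and $a$ lies in a hyperplane. In this way a question about powers becomes a question about subvarieties, for all $m$ simultaneously.

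The following notion turns such a statement into a probability bound. Let $G$ be a linear algebraic group over an algebraically closed field and let $\Gamma$ be a countable subgroup of $G$.

\begin{dfn}
A \emph{$(q,N)$-box} is an array $(g_{ij})\in\Gamma^{qN}$, $1\le i\le q$, $1\le j\le N$. Its $i$-th \emph{side} is $(g_{i1},\dots,g_{iN})$, and its \emph{products} are the $N^q$ elements $g_{1j_1}\cdots g_{qj_q}$. A set $Z\subseteq\Gamma$ is \emph{$(q,N)$-sparse} if the boxes all of whose products belong to $Z$ form a nowhere dense subset of $G^{qN}$ in the Zariski topology.
\end{dfn}

For a $\Gamma$-valued random variable $Y$, let $\varrho(Y)$ be the supremum of the norms of its averaging operators on the spaces $\ell^2(\Gamma/L)$, where $L$ runs over the subgroups of $\Gamma$ whose Zariski closure has dimension less than $\dim G$.

\begin{thmB}
Let $d=\dim G\ge1$ and let $Z\subseteq\Gamma$ be $(q,N)$-sparse. There is a constant $C$ such that, for all independent $\Gamma$-valued random variables $Y_1,\dots,Y_{qd}$,
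$$\Prob(Y_1\cdots Y_{qd}\in Z)\le C\max_i\varrho(Y_i)^{\,2^{-d}N^{-q}}.$$
\end{thmB}

Most of the paper is devoted to showing that the proper powers can be treated in this way.

\begin{thmC}
For every $d$ there are $q$ and $N$ with the following property. Let $G$ be the automorphism group of a nontrivial adjoint Chevalley group of dimension at most $d$, and let $R$ be a finitely generated integral domain of any characteristic. Then $\Pow(G(R))$ is a finite union of $(q,N)$-sparse subsets of $G(R)$.
\end{thmC}

In general the scalar matrices of the sketch are replaced by the points of indeterminacy of a spectral projection, which have codimension at least two, and the determinant is replaced by an auxiliary polynomial. As there is no moment assumption, we cannot suppose that some side of a box consists of small matrices. A volume argument shows that some side is small relative to the products, for a suitable choice of norms.

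The only deep recent input is the uniform spectral gap from the preprint \cite{BB1}. It is used to bound $\varrho$, and Theorems B and C do not depend on it. Several other ideas are borrowed. The counting of boxes is that of Erd\H os \cite{Er}. For common divisors attached to subvarieties of codimension two see Silverman \cite{Si}, and for their estimation by auxiliary polynomials see \cite{GP,Ba}. The colouring in Section \ref{sec:arith} is the division into approximation classes familiar from Roth's theorem. The volume argument is a form of the supermultiplicativity of Gurvits' capacity \cite{Gu}.

\section{Random walks, subvarieties and spectral gaps}

\subsection{Subvarieties}
Let $\Gamma\le G$ be as in Theorem B. Clearly $\varrho(Y)\le1$ and $\varrho(aYb)=\varrho(Y)$ for $a,b\in\Gamma$. For independent $Y,Y'$ we have $\varrho(YY')\le\varrho(Y)\varrho(Y')$.

Embed $G$ in a special linear group, and hence as a closed subset of a space of matrices. The degree of a closed set is the sum of the degrees of its irreducible components. It is invariant under translations, and $\deg(V\cap V')\le\deg V\deg V'$. The next lemma is a variant of \cite[Theorem 1.3]{BB1}, which deals with connected semisimple groups.

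\begin{lemma}\label{variety}
Let $0\le j\le d$, and let $V\subseteq G$ be closed, of dimension less than $j$ and degree at most $\Delta$. If $Y_1,\dots,Y_j$ are independent and $\varrho(Y_i)\le\varrho\le1$, then
$\Prob(Y_1\cdots Y_j\in V)\le C(\Delta,j)\varrho^{2^{-j}}$.
\end{lemma}

\begin{proof}
For $j=0$ the set $V$ is empty. Let $j\ge1$. We may assume that $V$ is irreducible. Let $Y_1'$ be an independent copy of $Y_1$. By the Cauchy--Schwarz inequality,
$$\Prob(Y_1\cdots Y_j\in V)^2\le\Prob\big(Y_2\cdots Y_j\in Y_1^{-1}V\cap Y_1'^{-1}V\big).$$
The closure of the stabilizer $L$ of $V$ in $\Gamma$ has dimension at most $\dim V<d$. The probability that $Y_1^{-1}V=Y_1'^{-1}V$ is the squared norm in $\ell^2(\Gamma/L)$ of the law of $Y_1^{-1}L$, so it is at most $\varrho^2$. When the two translates differ, their intersection has dimension less than $j-1$ and degree at most $\Delta^2$, and we apply induction.
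\end{proof}

\subsection{Linear groups}
From now on, except in Section \ref{sec:box}, $H$ is a nontrivial adjoint Chevalley group of dimension $d$ with a fixed pinning, $\Theta$ is the group of automorphisms of its Dynkin diagram, and $G=H\rtimes\Theta$ is its automorphism group.

\begin{thm}[Becker--Breuillard {\cite[Theorem 1.1]{BB1}}]\label{BB}
For every $d$ there is $\eps_d>0$ with the following property. Let $\mathbf G\le\GL_d$ be a connected semisimple group over any field, and let $L\le\Gamma_0$ be countable groups of points of $\mathbf G$, with $L$ not Zariski dense. If a finite set $\Sigma_0\subseteq\Gamma_0$ generates a Zariski-dense subgroup, then every unit vector of $\ell^2(\Gamma_0/L)$ is moved by at least $\eps_d$ by some element of $\Sigma_0$.
\end{thm}

We pass to the disconnected group $G$ as in the introduction of \cite{BB1}.

\begin{corol}\label{gap}
There is $\eps=\eps(d)\in(0,1)$ such that the following holds. Let $\Gamma\le G$ be countable, and suppose that the law $\mu$ of $Y$ is at least $\beta>0$ on a set $\Sigma$ such that the closure of $\langle\Sigma^{-1}\Sigma\rangle$ contains $H$. Then $\varrho(Y)\le1-\eps\beta$.
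\end{corol}

\begin{proof}
Let $L$ be as in the definition of $\varrho$ and let $\xi\in\ell^2(\Gamma/L)$ be a unit vector. The group $\Gamma_0=\Gamma\cap H$ has at most $|\Theta|$ orbits on $\Gamma/L$, and its stabilizers are not dense in $H$. On one of the orbits $\xi$ has norm at least $|\Theta|^{-1/2}$. The dense subgroup $\langle\Sigma^{-1}\Sigma\rangle\cap H$ of $H$ is generated by words of length at most $2|\Theta|$ in the finite set $\Sigma^{-1}\Sigma$. By Theorem \ref{BB} there are therefore $s,s'\in\Sigma$ with $\|s\xi-s'\xi\|\ge2\eps'$, where $\eps'=\eps_d|\Theta|^{-3/2}/4$. For $\eta=\sum_g\mu(g)g\xi$ we get
$$1-\|\eta\|^2=\sum_g\mu(g)\|g\xi-\eta\|^2\ge\beta\eps'^2 .$$
Finally, $|\Theta|$ is bounded in terms of $d$.
\end{proof}

\begin{lemma}\label{aperiodic}
Let $\Gamma\le G$ be generated by a finite set $\Sigma$. Suppose that the closure of $\Gamma$ contains $H$ and that $\Gamma$ permutes the simple factors of $H$ transitively. Then for some $j$ the closure of $\Gamma_j:=\langle\Sigma^{-j}\Sigma^j\rangle$ contains $H$.
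\end{lemma}

\begin{proof}
We have $\Gamma_j\le\Gamma_{j+1}$ and $s^{-1}\Gamma_js\le\Gamma_{j+1}$ for $s\in\Sigma$. So the identity components of the closures of the $\Gamma_j$ stabilize at a connected subgroup of $H$ normalized by $\Gamma$. This subgroup is $H$ or is trivial. In the second case all $\Gamma_j$ are finite. Fix $s\in\Sigma$. Then $M=\bigcup_{i,j\ge1}s^i\Gamma_js^{-i}$ is a locally finite group normalized by $s$, and $\Sigma\subseteq sM$. Hence $\Gamma=\langle s\rangle M$ has no nonabelian free subgroup, contrary to the Tits alternative \cite{Ti}.
\end{proof}

\section{The box method}\label{sec:box}

\begin{proof}[Proof of Theorem B]
Put $\varrho=\max_i\varrho(Y_i)$. Write $Y_1\cdots Y_{qd}=X_1\cdots X_q$, where each $X_i$ is a product of $d$ consecutive factors. Let $X_{i1},\dots,X_{iN}$ be copies of $X_i$, all $qN$ of them independent. Applying Jensen's inequality once for each side, we find
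\begin{equation}\label{jensen}
\Prob\big(\text{all products of }(X_{ij})\text{ lie in }Z\big)\ge\Prob(X_1\cdots X_q\in Z)^{N^q}.
\end{equation}
There is a polynomial $\Phi$ which vanishes on every box with all products in $Z$, but does not vanish identically on any component of $G^{qN}$. Substitute the $X_{ij}$ into $\Phi$ one at a time. Suppose that, so far, the resulting polynomial does not vanish identically on any component of the space of the remaining variables. The values of the next variable which destroy this property lie in a closed subset of $G$ of dimension less than $d$, whose degree is bounded in terms of $G$, $q$, $N$ and $\deg\Phi$. Lemma \ref{variety} now shows that the left side of \eqref{jensen} is $O(\varrho^{2^{-d}})$.
\end{proof}

We record two obvious facts. A nowhere dense subset of $G$ is $(q,N)$-sparse for all $q$ and $N$. Also, a $(q,N)$-sparse set is $(q',N')$-sparse whenever $q'\ge q$ and $N'\ge N$: discard the extra columns, and multiply the $q$-th side on the right by the first entries of the later sides.

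\section{Proof of Theorem A}

\subsection{Reduction}

\begin{lemma}\label{reduction}
Let $\Gamma$ be as in Theorem A. There are a group $G=H\rtimes\Theta$ with $\dim H\le n^2$, a finitely generated domain $R$ and a homomorphism $\Gamma\to G(R)$, such that the image has Zariski closure containing $H$ and permutes the simple factors of $H$ transitively.
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of $\Gamma$ over an algebraically closed field. Since $\mathbf G^\circ$ is not solvable, the adjoint group of its quotient by the radical is nontrivial. The group $\Gamma$ acts on this adjoint group by conjugation. Let $H$ be the product of one $\Gamma$-orbit of its simple factors. We get a homomorphism from $\Gamma$ to the automorphism group $G$ of $H$, and the image of $\Gamma\cap\mathbf G^\circ$ is dense in $H$. As $\Gamma$ is finitely generated, its image lies in $G(R)$ for a finitely generated domain $R$.
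\end{proof}

\subsection{Completion of the proof}
The homomorphism of Lemma \ref{reduction} takes proper powers to proper powers. For a $\Gamma$-valued variable $Y$, let $\varrho(Y)$ refer to its image, inside the image of $\Gamma$. Theorems B and C give $k_0$ and $c_0>0$, bounded above and below in terms of $n$, and $C_0=C_0(\Gamma)$, such that
\begin{equation}\label{oneshot}
\Prob\big(Y_1\cdots Y_{k_0}\in\Pow(\Gamma)\big)\le C_0\max_i\varrho(Y_i)^{c_0}
\end{equation}
for all independent $Y_1,\dots,Y_{k_0}$.

Divide the $k$ steps of the walk into $k_0$ consecutive runs of length at least $\lfloor k/k_0\rfloor$. Let $Y_i$ be the product of the $i$-th run, with $a$ absorbed into $Y_1$ and $b$ into $Y_{k_0}$. In case 1 of Theorem A, Corollary \ref{gap} gives
$$\varrho(Y_i)\le(1-\eps\beta)^{\lfloor k/k_0\rfloor}\le e\cdot e^{-\eps\beta k/k_0},$$
and \eqref{oneshot} is the required bound. If $\Sigma$ is a symmetric generating set, then $\langle\Sigma^{-1}\Sigma\rangle$ has index at most two, so this case applies with $\beta=1/|\Sigma|$.

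In case 2 choose a finite generating set $\Sigma$ in the support of $\mu$. Lemma \ref{aperiodic}, and Corollary \ref{gap} applied to $\Sigma^j$, give $\varrho(w_j)<1$ for some $j$. Then $\varrho(Y_i)\le\varrho(w_j)^{\lfloor k/(jk_0)\rfloor}$. This proves Theorem A, assuming Theorem C. \qed

\smallskip
The steps need not be identically distributed. If the $i$-th step satisfies the hypothesis of case 1 with a constant $\beta_i$, dividing the steps according to the partial sums of the $\beta_i$ gives the bound $Ce^{-c\sum\beta_i}$.

\subsection{Two examples}

\begin{proof}[Proof of Proposition \ref{sharp}]
1. For $g\in\SL_2(\Z)$ the matrix $\left(\begin{smallmatrix}g&0\\0&g\end{smallmatrix}\right)$ is the square of $\left(\begin{smallmatrix}0&g\\I&0\end{smallmatrix}\right)\in\SL_4(\Z)$. So the squares contain a copy of $\SL_2(\Z)$. Let $\Sigma$ consist of the $24$ elementary matrices $e_{ij}(\pm1)$, together with a basis of a free subgroup of rank $t$ of this copy and the inverses of the basis. The walk stays in the copy for $k$ steps with probability at least $(1-24/|\Sigma|)^k$. By Kesten's formula for free groups its spectral radius is at most $(24+2\sqrt{2t-1})/|\Sigma|$, which tends to $0$.

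2. Let $t=(t_1,\dots,t_4)$ be variables, and let $\Sigma(t)\subseteq\SL_3(\Z[t])$ consist of the $21$ matrices $I$, $e_{ij}(\pm1)$ and $e_{12}(\pm t_i)$. Over the algebraic closure of $\Q(t)$, every product of $k$ of them has a square root in $\SL_3$: take a square root in $\GL_3$ and change its sign if necessary. Write each of these roots as a product of elementary matrices, and let $A$ be the ring generated over $\Z[t]$ by the finitely many entries involved.

There is a nonconstant $\Delta\in\Z[t]$ such that $\operatorname{Spec}(A\otimes\Q)$ is finite, \'etale and surjective over $\{\Delta\ne0\}$. Let $V$ be its restriction to the closed threefold $\{\Delta=1\}\subseteq\mathbb A^4_\Q$. Embed $V$ in an affine space and intersect it with a general rational affine subspace of codimension two, obtaining a curve $V'$. The pairs of distinct points of $V$ with the same image in $\mathbb A^4$ form a variety of dimension at most three, and containing a given pair imposes four conditions on the subspace. So $V'$ contains no such pair. Thus $V'\to\mathbb A^4_\Q$ is finite, unramified and injective on geometric points, and hence is a closed immersion.

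It follows that on $V'$ each generator of $A$ is a polynomial in $t$ with coefficients in $\Z[1/\nu]$, for some $\nu\ge2$. Some $t_i$ is nonconstant on a component of $V'$, so there is $z\in V'(\overline\Q)$ with $t_i(z)=\nu^{-j}$ for some $j\ge1$. The ring $R=\Z[t(z)]$ contains $1/\nu$, so evaluation at $z$ maps $A$ into $R$. By the commutator relations, $\Sigma=\Sigma(t(z))$ generates the group $\Gamma$ generated by all elementary matrices over $R$. This group contains the specializations of all our square roots.
\end{proof}

\section{Powers in algebraic groups}\label{sec:alg}

This section constructs the polynomials used in the proof of Theorem C.

\subsection{Notation and the power map}
Let $\Omega$ be the algebraic closure of a prime field. Let $T\le B$ be the torus and the Borel subgroup of the pinning of $H$, and let $x_\alpha$ and $e_\alpha$ be the root subgroups and root vectors of the simple roots. Every automorphism of $H$ stabilizes a Borel subgroup \cite[Theorem 7.2]{St}. So for $\sigma\in\Theta$, over any algebraically closed field, every element of $\sigma H$ is $H$-conjugate to an element of $\sigma B$. For $y=\sigma tu\in\sigma B$, with $t\in T$ and $u$ unipotent, and for a $\sigma$-orbit $O$ of simple roots, put
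$$z_O(y):=\prod_{\alpha\in O}\alpha(t).$$
This function is invariant under conjugation by $B$.

Let $m$ be prime, $y=\sigma_1tu\in\sigma_1B$ and $\sigma=\sigma_1^m$. The $T$-component of $y^m\in\sigma B$ is $\prod_{i<m}\sigma_1^{-i}t\sigma_1^i$. Therefore, for a $\sigma_1$-orbit $O$:
\begin{itemize}
\item[(a)] if $m\nmid|O|$, then $O$ is a $\sigma$-orbit and $z_O(y^m)=z_O(y)^m$;
\item[(b)] if $m\mid|O|$, then $O$ splits into $m$ orbits $O'$ of $\sigma$, and $z_{O'}(y^m)=z_O(y)$ for each of them.
\end{itemize}

Call $x^m$ a \emph{tame power} of $x\in G$ if $m$ is a prime which does not divide the order of the image of $x$ in $\Theta$.

\begin{lemma}\label{wild}
The elements $x^m$, where $m$ is a prime dividing the order of the image of $x$ in $\Theta$, form a nowhere dense subset of $G$.
\end{lemma}

\begin{proof}
There are finitely many choices for $m$ and for the image $\sigma_1$ of $x$. Some $\sigma_1$-orbit has size divisible by $m$. By (b), $x^m$ is conjugate into a proper closed subset $\{z_{O'}=z_{O''}\}$ of $\sigma_1^mB$ which is stable under conjugation by $B$. The union of the $H$-conjugates of this subset has dimension less than $\dim H/B+\dim B=d$.
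\end{proof}

For the rest of this section we fix $\sigma\in\Theta$ which \emph{permutes the simple factors of $H$ transitively}, and we put $G_\sigma=H\rtimes\langle\sigma\rangle$.

\begin{lemma}\label{theta}
If $\sigma_1\in\langle\sigma\rangle$ and $\sigma=\sigma_1^m$, then there is $\theta\in\Theta$ which preserves every $\sigma$-orbit of simple roots and satisfies $\theta\sigma_1\theta^{-1}=\sigma$.
\end{lemma}

\begin{proof}
Here $m$ is prime to the order of $\sigma_1$. Let the diagram have $j$ components, and let $\delta$ be the restriction of $\sigma_1^j$ to one of them. There is an automorphism $\iota$ of this component which preserves the $\delta$-orbits and satisfies $\iota\delta\iota^{-1}=\delta^m$. Indeed, we may take $\iota=1$ unless $\delta$ is a triality and $m\equiv2\pmod3$, in which case we take a transposition. Define $\theta(\sigma_1^i\alpha)=\sigma^i\iota\alpha$ for $\alpha$ in this component.
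\end{proof}

\subsection{A spectral projection}
Let $r_0$ be the least multiplicity of $1$ as an eigenvalue of $\Ad(g)$ on $\Lie H$, for $g\in\sigma H$. Write the characteristic polynomial of $\Ad(g)$ as $(X-1)^{r_0}p_g(X)$, and put $D(g)=p_g(1)$. When $D(g)\ne0$, let $\pi(g)$ be the projection onto the generalized $1$-eigenspace of $\Ad(g)$ along the other generalized eigenspaces. The map $\pi$ is equivariant under conjugation by $H$. The B\'ezout identity for $(X-1)^{r_0}$ and $p_g$ shows that it is regular on $\{D\ne0\}$.

\begin{lemma}\label{pole}
The map $\pi$ does not extend to a regular map on $\sigma H$.
\end{lemma}

\begin{proof}
Fix a $\sigma$-orbit $O$ of simple roots and $\alpha\in O$, and consider $y=\sigma tx_\alpha(1)$ with $t\in T$. Since $D$ does not vanish identically on $\sigma B$, and $D(\sigma tu)=D(\sigma t)$, we have $D(y)\ne0$ for general $t$. As $H$ is adjoint, there is a unique $h_0\in\Lie T$ on which all simple roots take the value $1$, and it is fixed by $\sigma$.

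Work in the quotient of $\Lie B$ by the root spaces of the non-simple positive roots. The span of the $e_\beta$, $\beta\in O$, is stable under $\Ad(y)$. It acts there by a weighted cyclic shift $A$, and $A^{|O|}$ is the scalar $z=z_O(y)$. Moreover $\Ad(y)h_0=h_0-Ae_\alpha$. For $z\ne1$ it follows that
$$\pi(y)h_0=h_0-(1-A)^{-1}Ae_\alpha=h_0-(1-z)^{-1}(A+\dots+A^{|O|})e_\alpha .$$
The coefficient of $e_\alpha$ is $z/(z-1)$, which is not a regular function of $t$.
\end{proof}

Let $\mathcal D$ be the least effective divisor on $\sigma H$ which bounds the poles of all matrix entries of $\pi$. It is nonzero by Lemma \ref{pole} and the smoothness of $\sigma H$. The Picard group of $H$ is finite, so $e\mathcal D$ is the divisor of a regular function $f$ for some $e\ge1$. This function is nonconstant and divides a power of $D$. The divisor $\mathcal D$ is invariant under conjugation, and the units on $H\times H$ are constant, so $f$ is invariant under conjugation by $H$. It is then invariant under $G_\sigma$, because $\sigma g\sigma^{-1}$ is the conjugate of $g$ by $\sigma g^{-1}\in H$.

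Let $\mathcal W$ be the finite set consisting of $f$ and of the matrix entries of $f\pi^{\otimes e}$, with respect to a Chevalley basis. These are regular functions, and the ideal $I$ which they generate is stable under conjugation. At the generic point of any prime divisor either $f$ or one of the $f\pi_{ij}^e$ is a unit. Hence
\begin{equation}\label{codim}
\dim\Omega[\sigma H]/I\le d-2 .
\end{equation}

Let $U\subseteq\Omega[\sigma H]$ be the span of the functions $g\mapsto f(gh)$, $h\in H$, and put $l=\dim U$.

\begin{lemma}\label{tau}
There is a representation $\tau:G_\sigma\to\GL_l$, injective on $H(\Omega)$, whose matrix coefficients on $\sigma H$ span $U$. The determinant of the $l\times l$ matrix $(f(y_ih_j))$ is not identically zero for $y_i\in\sigma H$, $h_j\in H$.
\end{lemma}

\begin{proof}
For $g\in\sigma^jH$ and $\varphi\in U$ put $(\tau(g)\varphi)(y)=\varphi(\sigma^{-j}yg)$. If $\varphi(y)=f(yh)$, this equals $f(y\cdot gh\sigma^{-j})$, so $\tau$ is a representation on $U$. For $g\in\sigma H$ the same value is $f(g\cdot h\sigma^{-1}y)$, and as functions of $g$ these span $U$. The kernel of $\tau$ in $H(\Omega)$ is a $\sigma$-stable product of simple factors. It is not $H$, since $f$ is nonconstant, so it is trivial. The last assertion holds because the translates of $f$ span $U$ and the evaluations at points span its dual.
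\end{proof}

Note that $\det\tau$ is $1$ on $H$ and is a root of unity on $\sigma H$.

\begin{lemma}\label{monomial}
The restriction of $f$ to $\sigma B$ is a linear combination of Laurent monomials in the $z_O$. If $\chi$ is a monomial which occurs and $y\in\sigma B$, then $\chi(y)$ is a root of unity times an eigenvalue of $\tau(y)$.
\end{lemma}

\begin{proof}
Conjugation by a regular dominant $\sigma$-invariant cocharacter contracts $\sigma tu$ to $\sigma t$. So neither $f$ nor the eigenvalues of $\tau$ depend on $u$. The function $t\mapsto f(\sigma t)$ is a combination of characters $\chi$ of $T$. They are $\sigma$-invariant, because $f$ is invariant under conjugation by $T$. As the simple roots form a basis of the character group, each $\chi$ is a monomial in the $z_O$. Since $f$ is a matrix coefficient of $\tau$, the character $\chi$ is a weight of $\tau$. On its weight space $\tau(\sigma t)$ acts as $\chi(t)\tau(\sigma)$, and $\tau(\sigma)$ has finite order.
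\end{proof}

\subsection{Invariants}
Let $N\ge2$, let $H$ act on $H^N$ by simultaneous conjugation, and write $\mathbf s=(s_1,\dots,s_N)$ for a point of $H^N$. Put $\II=\Omega[H^N]^H$ and $\KK=\Omega(H^N)$.

\begin{lemma}\label{invariants}
\begin{itemize}
\item[1.] Every nonzero $H$-stable ideal of $\Omega[H^N]$ contains a nonzero element of $\II$.
\item[2.] Every $\KK$-subspace of $\KK^j$ which is stable under the coordinatewise action of $H$ is spanned by vectors in $\II^j$.
\item[3.] The ring $\II$ is integral over the $\Omega$-algebra generated by the coefficients of the characteristic polynomials of words in $\tau(s_1),\dots,\tau(s_N)$.
\end{itemize}
\end{lemma}

\begin{proof}
1. The tuples contained in a conjugate of a given proper parabolic subgroup $P$ form a set of dimension at most $d+(N-1)\dim P<Nd$. So there is a tuple outside the zero set of the ideal which is contained in no proper parabolic subgroup. Its orbit is closed by the Hilbert--Mumford criterion. Disjoint closed invariant sets are separated by an invariant \cite{MFK}, so some nonzero invariant vanishes on the zero set of the ideal. A power of it belongs to the ideal.

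2. The reduced echelon basis is unique, so its coordinates are invariant rational functions. Their common denominators form a nonzero $H$-stable ideal. Apply part 1.

3. For a closed reductive subgroup $H'$ of $\GL_l$, the ring $\Omega[H'^N]^{H'}$ is finite over the image of $\Omega[\GL_l^N]^{\GL_l}$. This is due to Vinberg \cite{Vi} in characteristic zero and to Martin \cite[Theorem 1.1]{Ma} in positive characteristic. The latter ring is generated by the coefficients of the characteristic polynomials of words and the inverses of the determinants \cite{Pr,Do}. Take $H'=\tau(H)$. The homomorphism $H\to H'$ is bijective, so a power of every element of $\II$ comes from $\Omega[H'^N]^{H'}$.
\end{proof}

\subsection{The auxiliary polynomials}
For $(a,\mathbf s)\in\sigma H\times H^N$ put $\xi_j=f(as_j)$. Let $\chi_i(a)$ be the $i$-th elementary symmetric function of the eigenvalues of $\tau(a)$.

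\begin{prop}\label{aux}
There is $c_1$ such that for every $N>\max(l,d)$ there are nonzero $Q\in\II$ and $P\in\Omega[\sigma H\times H^N]$ with the following properties.
\begin{itemize}
\item[1.] For every set $J$ of $l$ indices and every $1\le i\le l$, the function $Q\chi_i(a)$ is a homogeneous polynomial of degree $i$ in $(\xi_j)_{j\in J}$ with coefficients in $\II$.
\item[2.] For every set $J$ of $d+1$ indices, $Q$ belongs to the ideal generated by $(\xi_j)_{j\in J}$.
\item[3.] $P$ is a polynomial of degree at most $c_1\sqrt N$ in $\xi_1,\dots,\xi_N$ with coefficients in $\II$. For every $j$ it belongs to the ideal $I_j$ generated by the functions $W(as_j)$, $W\in\mathcal W$.
\end{itemize}
\end{prop}

\begin{proof}
It suffices to find a function $Q$ for each of the finitely many conditions in 1 and 2, and to take their product.

1. By Lemma \ref{tau} the $\xi_j$, $j\in J$, form a basis of $U\otimes\KK$, and $\chi_i$ is a form of degree $i$ in elements of $U$. So there is a relation $Q\chi_i=p((\xi_j)_{j\in J})$, where $0\ne Q\in\KK$ and $p$ is a form of degree $i$ over $\KK$. The functions $\chi_i$ and $\xi_j$ are invariant under simultaneous conjugation of $a$ and $\mathbf s$. So the space of all such relations $(Q,p)$ is $H$-stable, and Lemma \ref{invariants}(2) applies.

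2. The variety of $(a,(s_j)_{j\in J})$ with $\xi_j=0$ for all $j\in J$ has dimension $d+(d+1)(d-1)<d(d+1)$. So its projection to $H^{d+1}$ is not dense. By the Nullstellensatz, the ideal in question meets $\Omega[H^N]$ in a nonzero $H$-stable ideal. Apply Lemma \ref{invariants}(1).

3. For $\delta\ge1$ let $U_\delta$ be the span of the products of at most $\delta$ elements of $U$. Since $\tau$ is injective on $H(\Omega)$, the space $U$ contains $d$ algebraically independent functions, and $\dim U_\delta\ge\delta^d/d!$. By \eqref{codim}, the image of $U_\delta$ in $\Omega[\sigma H]/I$ has dimension at most $c_2\delta^{d-2}$, for some $c_2$ independent of $\delta$. Right translation by $s_j$ is an automorphism of $\KK[\sigma H]$ which preserves $U_\delta\otimes\KK$ and takes $I\KK[\sigma H]$ to $I_j\KK[\sigma H]$. So membership in the latter ideal imposes at most $c_2\delta^{d-2}$ linear conditions on $U_\delta\otimes\KK$. Take the least $\delta$ with $\delta^2>d!\,c_2N$. Then some nonzero element of $U_\delta\otimes\KK$ satisfies the conditions for all $j$.

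This element is $p(\xi_1,\dots,\xi_N)$ for a polynomial $p$ over $\KK$ of degree at most $\delta$. The polynomials $p$ of degree at most $\delta$ for which $p(\xi)$ satisfies the conditions form an $H$-stable space. By Lemma \ref{invariants}(2) we may take the coefficients of $p$ in $\II$, still with $p(\xi)\ne0$. Finally, the functions $\varphi\in\Omega[H^N]$ with $\varphi p(\xi)\in\bigcap_jI_j$ form a nonzero $H$-stable ideal. Choose a nonzero invariant $\varphi$ in it and put $P=\varphi p(\xi)$.
\end{proof}

\subsection{Choice of the parameters}\label{parameters}
Fix $N>\max(l,d)$ so large that
\begin{equation}\label{N}
\tfrac13(N-101l)\ge4dc_1\sqrt N+2,
\end{equation}
and fix $P$ and $Q$ as in Proposition \ref{aux}. Let $\varphi$ be $Q$, or one of the finitely many coefficients in $\II$ which occur in parts 1 and 3. Fix a monic equation for each $\varphi$ as in Lemma \ref{invariants}(3). Eigenvalues are bounded by operator norms, and the roots of a monic polynomial are bounded in terms of its coefficients. So there is $E\ge1$, depending only on the degrees and words in these equations, such that over any local field containing the coefficients, and for \emph{any} operator norm,
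\begin{equation}\label{E}
\max_j\|\tau(s_j)\|\le e^t\quad\Longrightarrow\quad\log|\varphi(\mathbf s)|\le Et+O(1).
\end{equation}
The term $O(1)$ depends on the absolute values of the coefficients of the equations, but not on the norm. Finally, fix an integer
\begin{equation}\label{r}
r\ge4l^2(2N+d)E .
\end{equation}

\emph{We may assume that $N$ and $r$ are bounded independently of the characteristic.} To see this, note that the next section uses only the following facts:
\begin{itemize}
\item $f$ is nonconstant, is invariant under conjugation and divides a power of $D\ne0$, and $\mathcal W$ consists of $f$ and the entries of $f\pi^{\otimes e}$, which are regular;
\item $\tau$ is a representation, $f$ is one of its matrix coefficients, and the determinant in Lemma \ref{tau} is nonzero;
\item $P$ and $Q$ are nonzero, and the identities of Proposition \ref{aux} and the monic equations hold.
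\end{itemize}
(Lemma \ref{monomial} is a consequence of these.) They amount to finitely many polynomial identities and the nonvanishing of finitely many polynomials. For $\Omega=\overline\Q$, all the polynomials involved have coefficients in a finitely generated subring $R_0$. For all but finitely many primes $p$ we can reduce them by a homomorphism $R_0\to\overline\F_p$ without any of the nonzero ones vanishing. This gives data in characteristic $p$ with the same $l,c_1,N,E,r$. For each of the remaining primes we carry out the construction over $\overline\F_p$. In all cases $R_0\subseteq\Omega$ will denote a finitely generated ring over which the data and the identities are defined.

\section{Powers in groups of $S$-integral points}\label{sec:arith}

\subsection{Notation}
We keep $\sigma$ and the data of Section \ref{parameters}. Let $K_0$ be $\Q$ or $\F_p(t)$, according to the characteristic. Fix a finite set $S_0$ of places of $K_0$ containing the infinite place, and an integer $n_0$. Let $K$ be an extension of $K_0$ of degree at most $n_0$, let $S$ be the set of places above $S_0$, and let $\OO_S$ be the ring of $S$-integers. We suppose given an embedding of $R_0$ in $\OO_S$. Terms $O(1)$ may depend on the data, on $r$, on $S_0$ and on $n_0$, but not otherwise on $K$. In particular $|S|=O(1)$.

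The absolute value $|\cdot|_v$ is the modulus of Haar measure on $K_v$, extended to an algebraic closure. Thus the product formula holds, and
\begin{equation}\label{product}
\sum_{v\in S}\log|\xi|_v=-\sum_{v\notin S}\log|\xi|_v\ge0\qquad(0\ne\xi\in\OO_S).
\end{equation}

For a domain $R\supseteq R_0$, let $Z(R)$ be the set of $g\in\sigma H(R)$ such that $D(g)\ne0$ and $g$ is a tame power of an element of $G_\sigma(R)$. For $g\in Z(\OO_S)$ we have $f(g)\ne0$, and we put
$$\psi_v(g)=\log|f(g)|_v,\qquad\gamma_v(g)=-\log\max_{W\in\mathcal W}|W(g)|_v .$$
Let $\lambda_v(g)\ge0$ be the logarithm of the largest $v$-adic absolute value of an eigenvalue of $\tau(g)$, and put
$$h(g)=\sum_{v\in S}\lambda_v(g),\qquad\gamma(g)=\sum_{v\notin S}\gamma_v(g)\ge0 .$$
So $\gamma(g)$ is the logarithm of the norm of the greatest common divisor of the $W(g)$. The set $Z(\OO_S)$ and the functions $\psi_v$, $\lambda_v$, $h$ are invariant under conjugation by $H(\OO_S)$.

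\subsection{Two lemmas}
The first lemma says that powers have large common divisors.

\begin{lemma}\label{gcd}
For $g\in Z(\OO_S)$ we have $\psi_v(g)\le\lambda_v(g)+O(1)$ for $v\in S$, and
$$\gamma(g)\ge\sum_{v\in S}\psi_v(g)-\tfrac12h(g)-O(1).$$
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{monomial}, after conjugating $g$ into $\sigma B$ over $\overline K$.

Write $g=x^m$ as a tame power with $x\in\sigma_1H(\OO_S)$. Take $\theta$ from Lemma \ref{theta} and put $x'=\theta x\theta^{-1}\in\sigma H(\OO_S)$. The generalized $1$-eigenspace of $\Ad(x)$ has dimension at least $r_0$, since $x'\in\sigma H$. It is contained in that of $\Ad(g)$, which has dimension $r_0$. So the two spaces coincide, and so do their complements. Hence $D(x')\ne0$, $f(x')\ne0$ and $\pi(g)=\Ad(\theta)^{-1}\pi(x')\Ad(\theta)$. It follows that $f(x')\pi(g)^{\otimes e}$ has entries in $\OO_S$, and of course $f(x')\in\OO_S$. Therefore $|W(g)|_v\le|f(g)/f(x')|_v$ for all $W\in\mathcal W$ and $v\notin S$. By the product formula,
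\begin{equation}\label{ratio}
\gamma(g)\ge\sum_{v\in S}\big(\psi_v(g)-\log|f(x')|_v\big).
\end{equation}

Conjugate $x$ by $H(\overline K)$ to an element $y\in\sigma_1B$. Then $g$ is conjugate to $y^m$, and $x'$ is conjugate to $y'=\theta y\theta^{-1}\in\sigma B$. Since $\theta$ preserves the orbits and the power is tame, $z_O(y')^m=z_O(y)^m=z_O(y^m)$ for every $O$. By Lemma \ref{monomial}, every monomial $\chi$ occurring in $f$ satisfies $m\log|\chi(y')|_v\le\lambda_v(g)$. Thus $\log|f(x')|_v\le\lambda_v(g)/2+O(1)$, with a constant independent of $m$. Substitute this in \eqref{ratio}.
\end{proof}

The second lemma will find a small side in a box. By a \emph{ball} in $K_v^l$ we mean a compact convex balanced neighbourhood of $0$ if $v$ is archimedean, and a lattice over the valuation ring otherwise. A ball $\mathcal B$ defines the norm $\|w\|=\inf\{|c|_v\mid w\in c\mathcal B\}$ and a corresponding operator norm.

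\begin{lemma}\label{volume}
Let $F_1,\dots,F_r$ be finite nonempty subsets of $\SL_l(K_v)$ and let $b_0\in F_1\cdots F_r$. Suppose that for some operator norm $\|b_0^{-1}b\|\le e^A$ for all $b\in F_1\cdots F_r$. Then there are operator norms $\|\cdot\|_i$ and numbers $t_i\ge0$ such that
$$\|s^{-1}s'\|_i\le e^{t_i}\quad(s,s'\in F_i),\qquad t_1+\dots+t_r\le lA+O(1).$$
\end{lemma}

\begin{proof}
We first note that if $\mathcal B\subseteq\mathcal B'$ are balls, then every $w\in\mathcal B'$ has $\mathcal B$-norm at most $C_l\vol\mathcal B'/\vol\mathcal B$, where $C_l\ge1$ depends only on $l$. For non-archimedean $v$, the class of $w$ generates a submodule of $\mathcal B'/\mathcal B$ with at least $\|w\|$ elements. For archimedean $v$, John's theorem reduces the claim to a Euclidean ball $\mathcal B$, and then it follows by computing the volume of the double cone spanned by $w$ and the orthogonal section of $\mathcal B$.

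Let $\mathcal B_{r+1}$ be the given ball, and let $\mathcal B_i$ be the smallest ball containing $s\mathcal B_{i+1}$ for all $s\in F_i$. Put $t_i'=\log(\vol\mathcal B_i/\vol\mathcal B_{i+1})\ge0$. The ball $b_0^{-1}\mathcal B_1$ is the smallest one containing all $b_0^{-1}b\mathcal B_{r+1}$, so its vectors have norm at most $e^A$. Hence $\sum t_i'\le lA$. For $s,s'\in F_i$, the ball $s^{-1}\mathcal B_i$ has the same volume as $\mathcal B_i$ and contains both $\mathcal B_{i+1}$ and $s^{-1}s'\mathcal B_{i+1}$. So we can take the norm defined by $\mathcal B_{i+1}$, and $t_i=t_i'+\log C_l$.
\end{proof}

\subsection{Generic boxes}
Consider boxes with $r+2$ sides $F_0,\dots,F_{r+1}$, each of length $N+1$, where $F_0$ has entries in $\sigma H$ and the other sides have entries in $H$. They form an irreducible variety $\mathcal X$. We attach two kinds of objects to such a box.

First, let $y_1,\dots,y_l$ and $h_1,\dots,h_l$ be the first $l$ entries of $F_0$ and of $F_{r+1}$. For $b\in F_1\cdots F_r$ put $M(b)=(f(y_ibh_j))_{i,j}$. Its entries are values of $f$ at products of the box. Let $b_0$ be the product of the first entries of $F_1,\dots,F_r$.

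Second, choose an entry from each side, and choose $1\le i\le r$. Write the product of the chosen entries as $ysy'$, where $s$ is the entry from $F_i$. Let $s_1',\dots,s_N'$ be the other entries of $F_i$, and put
\begin{equation}\label{as}
a=y'ys\in\sigma H,\qquad s_j=s^{-1}s_j'\in H .
\end{equation}
Then $a$ is conjugate by $y'$ to the product $ysy'$, and $as_j$ is conjugate by $y'$ to the product $ys_j'y'$. The resulting map $\mathcal X\to\sigma H\times H^N$ is surjective.

Let $\Phi$ be the product of $\det M(b_0)$, of the difference of the values of $f$ at two fixed distinct products of the box, and of the functions $P(a,\mathbf s)Q(\mathbf s)$ for all choices in \eqref{as}. This is a nonzero regular function on $\mathcal X$, defined over $R_0$. Call a box \emph{generic} if $\Phi$ does not vanish on it.

\begin{prop}\label{colour}
The set $Z(\OO_S)$ can be coloured with $O(1)$ colours so that no generic box in $\mathcal X(\OO_S)$ has all its products in one colour class.
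\end{prop}

\begin{proof}
Put $\eps=1/100$, and let $h_*$ be a large constant, to be fixed at the end. For $g\in Z(\OO_S)$, Lemma \ref{gcd} and \eqref{product} give
$$\sum_{v\in S}|\psi_v(g)|\le2\sum_{v\in S}\max(\psi_v(g),0)\le2h(g)+O(1).$$
If $h(g)\le h_*$, colour $g$ by the number $f(g)$. This number has bounded height and bounded degree over $K_0$, so by Northcott's theorem boundedly many colours are used. If $h(g)>h_*$, colour $g$ by the vector $\big(\lfloor|S|\psi_v(g)/(\eps h(g))\rfloor\big)_{v\in S}$. Again boundedly many colours are used. If $h_*$ is large enough, then to each colour of the second kind there correspond real numbers $c_v$ such that
\begin{equation}\label{profile}
|\psi_v(g)-c_vh(g)|\le\frac{\eps h(g)}{|S|}\quad\text{for all $g$ of this colour},\qquad\sum_{v\in S}|c_v|\le3 .
\end{equation}

Suppose that all products of a generic box have the same colour. As $f$ is not constant on them, the colour is of the second kind. Let $h>h_*$ be the maximum of $h(g)$ over the products $g$, and let $u_v$ be the maximum of $\max(\psi_v(g),0)$. By \eqref{profile},
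\begin{equation}\label{u}
\sum_{v\in S}u_v\le4h .
\end{equation}
The terms $O(1)$ below do not depend on $h_*$.

\smallskip
\emph{Step 1: a small side.} Since $f$ is a matrix coefficient of $\tau$, we have $M(b)=M_1\tau(b)M_2$, where the $l\times l$ matrices $M_1,M_2$ over $K$ do not depend on $b$. They are invertible because the box is generic. Thus
$$M_2^{-1}\tau(b_0^{-1}b)M_2=M(b_0)^{-1}M(b).$$
By Cramer's rule, for each $v\in S$ there is an operator norm such that, for all $b\in F_1\cdots F_r$,
$$\log\|\tau(b_0^{-1}b)\|\le A_v:=lu_v-\log|\det M(b_0)|_v+O(1).$$
By \eqref{product} and \eqref{u}, $\sum_{v\in S}A_v\le4lh+O(1)$. Apply Lemma \ref{volume} to the sets $\tau(F_i)$ at each $v\in S$, sum over $v$, and average over $i$. We obtain an index $1\le i\le r$, operator norms $\|\cdot\|_v$ and numbers $t_v\ge0$ such that $\|\tau(s^{-1}s')\|_v\le e^{t_v}$ for $s,s'\in F_i$, and
\begin{equation}\label{t}
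t:=\sum_{v\in S}t_v\le\frac{4l^2h}{r}+O(1).
\end{equation}
Define $a$ and $\mathbf s$ by \eqref{as}, using this index $i$ and a product at which the maximum $h$ is attained. Put $g_j=as_j$. Then $h(a)=h$, and the elements $g_j\in Z(\OO_S)$ satisfy $h(g_j)\le h$ and \eqref{profile}. The estimate \eqref{E} holds at $v$ with $t_v$ in place of $t$. We write $P$ and $Q$ for the nonzero $S$-integers $P(a,\mathbf s)$ and $Q(\mathbf s)$.

\smallskip
\emph{Step 2: a lower bound for the common divisors.} Divide the indices $1\le j\le N$ into at most $101$ classes according to the value of $\lfloor h(g_j)/(\eps h)\rfloor$. Call $j$ \emph{good} if its class has at least $l$ elements. At least $N-101l$ indices are good. Let $j$ be good, and let $J$ be a set of $l$ indices from its class. Put $\mu_v=\max_{j'\in J}\psi_v(g_{j'})$. By \eqref{profile}, $\mu_v\le\psi_v(g_j)+|c_v|\eps h+2\eps h/|S|$, so
$$\sum_{v\in S}\mu_v\le\sum_{v\in S}\psi_v(g_j)+5\eps h .$$
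Proposition \ref{aux}(1) and \eqref{E} give, for $1\le\nu\le l$,
$$\log|\chi_\nu(a)|_v\le\nu\mu_v+\big(Et_v-\log|Q|_v+O(1)\big).$$
By \eqref{E} for $Q$, we may take the expression in parentheses to be nonnegative. Bounding the roots of the characteristic polynomial by its coefficients, we get
$$\lambda_v(a)\le\mu_v+Et_v-\log|Q|_v+O(1).$$
Summing over $S$ and using \eqref{product}, we find that $\sum_{v\in S}\psi_v(g_j)\ge(1-5\eps)h-Et-O(1)$. Lemma \ref{gcd} now gives $\gamma(g_j)\ge h/3-Et-O(1)$ for every good $j$. Since $\gamma\ge0$,
\begin{equation}\label{lower}
\sum_{j=1}^N\gamma(g_j)\ge\tfrac13(N-101l)h-NEt-O(1).
\end{equation}

\smallskip
\emph{Step 3: an upper bound.} Let $v\notin S$. The identities of Proposition \ref{aux} are defined over $R_0\subseteq\OO_S$, and $a$ and $\mathbf s$ are $\OO_S$-points. By part 3, $\gamma_v(g_j)\le-\log|P|_v$ for every $j$. By part 2 and the fact that $f\in\mathcal W$, we have $\gamma_v(g_j)\le-\log|Q|_v$ for all but at most $d$ indices $j$. Hence
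$$\sum_{j=1}^N\gamma_v(g_j)\le-d\log|P|_v-N\log|Q|_v .$$
For $v\in S$, part 3 and \eqref{E} give $\log|P|_v\le c_1\sqrt N\,u_v+Et_v+O(1)$ and $\log|Q|_v\le Et_v+O(1)$. By \eqref{product} and \eqref{u},
\begin{equation}\label{upper}
\sum_{j=1}^N\gamma(g_j)\le4dc_1\sqrt N\,h+(N+d)Et+O(1).
\end{equation}

\smallskip
Comparing \eqref{lower} with \eqref{upper} and using \eqref{N}, we get $2h\le(2N+d)Et+O(1)$. By \eqref{t} and \eqref{r} the right side is at most $h+O(1)$. So $h=O(1)$, which is a contradiction once $h_*$ is large enough.
\end{proof}

\subsection{Completion of the proof of Theorem C}
We first pass from global fields to finitely generated domains.

\begin{corol}\label{domain}
Let $R\supseteq R_0$ be a finitely generated domain. Then $Z(R)$ can be coloured with finitely many colours so that no generic box in $\mathcal X(R)$ has all its products in one colour class.
\end{corol}

\begin{proof}
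We claim that there are $n_0$ and $S_0$, depending only on $R$, such that for every nonzero $y\in R$ there is a homomorphism $\phi:R\to\OO_S$ with $\phi(y)\ne0$, for some $K$ as above. By Noether normalization, in characteristic zero $R[1/\nu]$ is finite over a polynomial ring $\Z[1/\nu][X_1,\dots,X_j]$ for some $\nu\ge1$. In characteristic $p$, the ring $R$ is finite over $\F_p[X_1,\dots,X_j]$. The element $y$ divides a nonzero element $y_0$ of the polynomial ring. Give the variables values in $\Z$, respectively in $\F_p[t]$, at which $y_0$ does not vanish, and extend this homomorphism to $\phi:R\to\overline{K_0}$. The degree of the field $K$ generated over $K_0$ by the image is at most the number of module generators. The image is integral outside the places above $\infty$ and, in characteristic zero, the primes dividing $\nu$. This proves the claim. Note that $\phi$ is injective on $R_0$, which is algebraic over the prime ring.

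Let $C_1$ be the bound on the number of colours which Proposition \ref{colour} gives for $n_0$ and $S_0$. The colourings of $Z(R)$ with $C_1$ colours form a compact space, and each generic box with products in $Z(R)$ imposes a closed condition. So it suffices to deal with finitely many such boxes. Choose $\phi$ which does not annihilate the values of $\Phi$ on these boxes or the values of $D$ on their products. Then $\phi$ maps the boxes to generic boxes with products in $Z(\OO_S)$, and we pull back the colouring of Proposition \ref{colour}.
\end{proof}

\begin{proof}[Proof of Theorem C]
Now let $H$ be any nontrivial adjoint Chevalley group. We are free to enlarge $R$ to another finitely generated domain. Every proper power is a power with prime exponent. By Lemma \ref{wild}, it is enough to decompose, for each $\sigma\in\Theta$, the set $Z_\sigma$ of elements of $\sigma H(R)$ which are tame powers of elements of $G(R)$. If $x^m\in\sigma H$ is a tame power, then the image of $x$ in $\Theta$ generates $\langle\sigma\rangle$, so $x\in H\rtimes\langle\sigma\rangle$.

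Let $H'$ be the product of one $\sigma$-orbit of simple factors of $H$, and let $\sigma'$ be the restriction of $\sigma$ to $H'$. The projection $H\rtimes\langle\sigma\rangle\to H'\rtimes\langle\sigma'\rangle$ takes tame powers to tame powers. Take the data of Section \ref{parameters} for $(H',\sigma')$, and enlarge $R$ so that it contains $R_0$. The elements of $Z_\sigma$ whose projection satisfies $D=0$ form a nowhere dense set. Colour the remaining ones by pulling back the colouring of Corollary \ref{domain}. We claim that each colour class is $(r+2,N+1)$-sparse.

Consider the boxes in a given component of $G^{(r+2)(N+1)}$. If all products of one of them lie in $\sigma H$, then the $i$-th side lies in a single coset $\sigma_iH$ for each $0\le i\le r+1$, and $\sigma_0\cdots\sigma_{r+1}=\sigma$. Put $\eta_i=\sigma_{i+1}\cdots\sigma_{r+1}$, so that $\eta_{r+1}=1$. Replace $F_0$ by $F_0\eta_0$, and replace $F_i$ by $\eta_{i-1}^{-1}F_i\eta_i$ for $i\ge1$. This does not change the products, and afterwards $F_0$ lies in $\sigma H$ and the other sides lie in $H$. Projecting to $H'$, we obtain a surjective morphism from the given component to $\mathcal X$, which takes $R$-points to $R$-points. The pullback of $\Phi$ is not identically zero, and by Corollary \ref{domain} it vanishes on every box whose products lie in one colour class. This proves the claim.

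There are finitely many pairs $(H,\sigma)$ with $\dim H$ bounded, and for each of them $r$ and $N$ are bounded independently of $R$ and of its characteristic. By the last remark of Section \ref{sec:box}, one pair of parameters serves for all of them.
\end{proof}

\end{document}
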